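\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\FQ}{\mathbb{F}_q}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\Tr}{Tr}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title{Polynomial multiplication over large finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A classical problem in algebraic complexity asks how many bilinear multiplications are needed to multiply two polynomials of degree $n$ over $\FQ$. Kaminski and Bshouty gave the exact answer for $n\le q+1$. We give the exact answer whenever $C_rq^{r-1}\le 2n+1\le q^r$, for every $r\ge 2$ and a suitable constant $C_r$. Throughout these ranges, the Chinese remainder algorithm cannot be improved by a single multiplication.
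\end{abstract}

\maketitle

\section{Introduction}

The cost of multiplying polynomials depends on the field of constants, as Winograd \cite{Wi77} observed in 1977. A \emph{bilinear algorithm} of length $R$, for polynomials $u,v$ of degree at most $n$ over $\FQ$, is an identity
\begin{equation}\label{algorithm}
uv=\sum_{i=1}^R a_i(u)\,b_i(v)\,c_i,
\end{equation}
where the $a_i$ and $b_i$ are linear forms and the $c_i$ are polynomials of degree at most $2n$, all defined over $\FQ$. The least possible length is the \emph{bilinear complexity}, or tensor rank, of polynomial multiplication. We denote it by $M_q(n)$, and throughout we write
\[
N=2n+1
\]
for the number of coefficients of the product.

One always has $M_q(n)\ge N$, and evaluation followed by interpolation gives equality when $q\ge 2n$. In a smaller field there are too few points at which to evaluate. Brown and Dobkin \cite{BD80} used bounds from coding theory to show that $M_2(n)\ge 3.52n$ for large $n$. Kaminski and Bshouty \cite{KB89} proved that $M_q(n)\ge 3n-o(n)$ for each fixed $q$, and Kaminski \cite{Ka05} raised the constant $3$ by an amount of order $q^{-3}$. In the other direction, Chudnovsky and Chudnovsky \cite{CC88} obtained linear upper bounds by interpolating on curves of large genus. We refer to \cite{BCS97} for further background.

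Exact values are much harder to come by. Apart from computations in small cases, the widest range that we know of in the literature is the following.

\begin{thm}[\cite{KB89}]\label{KBthm}
If $q/2<n\le q+1$ then $M_q(n)=3n+1-\lfloor q/2\rfloor$.
\end{thm}

In this article we determine $M_q(n)$ for degrees as large as any fixed power of $q$.

\subsection{Chinese remaindering}

A \emph{place} is a monic irreducible polynomial over $\FQ$, or else the point at infinity, which has degree $1$. Let $\omega_q(N)$ be the largest number of distinct places whose degrees sum to at most $N$.

The product $uv$ can be recovered from its residues to pairwise coprime moduli of total degree $N$. A modulus of degree $d$ costs $2d-1$ multiplications, provided that $q\ge 2d-2$. Using as many moduli as possible leads to the classical bound
\begin{equation}\label{CRT}
M_q(n)\le 2N-\omega_q(N)\qquad (N\le q^r,\ q\ge 2r-2),
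\end{equation}
which we recall in Lemma \ref{upper}. Theorem \ref{KBthm} says that this is an equality when $q/2<n\le q+1$.

For multiplication \emph{modulo} a polynomial of degree $N$ with $s$ distinct irreducible factors, the matching lower bound $2N-s$ is a theorem of Winograd \cite{Wi77}, extended to all algebras by Alder and Strassen \cite{AS81}. That theorem does not apply to \eqref{algorithm}, because each of our inputs ranges over only half of the dimensions of the algebra.

\subsection{Principal findings}

Our main result is that \eqref{CRT} is nevertheless sharp.

\begin{thm}[Exact complexity]\label{main}
For every integer $r\ge 2$ there exists a constant $C_r$ such that the following holds. If
\[
C_rq^{r-1}\le 2n+1\le q^r,
\]
then
\[
M_q(n)=4n+2-\omega_q(2n+1).
\]
\end{thm}

In this range one has
\[
\omega_q(N)=\Bigl\lfloor \frac1r\Bigl(N+\sum_{d<r}(r-d)\pi_d\Bigr)\Bigr\rfloor,
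\]
where $\pi_d$ is the number of places of degree $d$. For instance, the case $r=3$ reads
\[
M_q(n)=4n+1-\Bigl\lfloor\frac{4n+q^2+3q}{6}\Bigr\rfloor
\qquad (C_3q^2\le 2n+1\le q^3).
\]
The theorem applies for all large $q$ whenever $n=q^{\tau+o(1)}$, where $\tau>1$ is fixed and is not an integer. It leaves open the transitional ranges $q^{r-1}<2n+1<C_rq^{r-1}$, and it does not determine $M_q(n)$ when $q$ is fixed and $n$ is large. We have not computed the constants $C_r$.

Our second result, which is a step towards the first, describes the optimal algorithms.

\begin{thm}[Optimal algorithms are local]\label{structure}
Let $r\ge 2$ and $\eps>0$. There exists $C=C(r,\eps)$ such that if $Cq^{r-1}\le 2n+1\le q^r$, then every algorithm \eqref{algorithm} of length $M_q(n)$ has the following property. For all but at most $\eps n$ indices $i$, there is a place $P$ of degree $r$ such that $a_i(u)$ and $b_i(v)$ depend only on the residues of $u$ and $v$ modulo $P$.
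\end{thm}

The argument begins with an approximate lower bound, which has no restriction on the parameters.

\begin{thm}[Approximate complexity]\label{approx}
For all $q$, all $n\ge 1$ and all integers $r\ge 2$, one has
\[
M_q(n)\ge \Bigl(2-\frac1r\Bigr)N-4\sqrt{Nq^{r-1}}.
\]
\end{thm}

\noindent Letting $r$ grow slowly, one obtains $M_q(n)\ge 4n-o(n)$ for fixed $q$ as a by-product.

\subsection{Methods}

Following Kaminski and Bshouty \cite{KB89}, we view an algorithm as a linear code whose words are Hankel forms, and we exploit the scarcity of irreducible polynomials of small degree. A single Hankel matrix has rank at most $n+1$, which is why that approach first meets an obstacle at $3n$. We instead apply the Koszul flattenings of Landsberg and Ottaviani \cite{LO15} to a whole space of Hankel forms. Their ranks can be computed from exterior powers of a vector bundle on the projective line, by a device familiar from the study of syzygies \cite{La89}. This proves Theorem \ref{approx}.

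The main work lies in removing the error term. An optimal algorithm nearly attains the approximate bound, and this forces every shortening of the code to grow slowly under multiplication by $1,t,\ldots,t^m$. As the code is defined over $\FQ$, it also grows slowly under multiplication by $1,t^q,\ldots,t^{qm}$, in a suitable product of residue fields. A linear Pl\"unnecke inequality \cite{Le14,Pe12} combines these two facts and yields many words of low weight, from which we deduce Theorem \ref{structure}. Finally, we must rule out a few accidental linear relations among the local products, since each of these could save a multiplication. A second use of the Frobenius map does so.

\subsection{Organisation}

In \S\ref{coding} we set up the coding interpretation, and in \S\ref{large} we prove Theorem \ref{approx}. Words of low weight are constructed in \S\ref{light}. We establish Theorem \ref{structure} in \S\ref{local} and Theorem \ref{main} in \S\ref{exact}.

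\section{A coding problem}\label{coding}

In this section we fix notation and collect the classical facts that we need.

Let $S_d$ be the space of forms of degree $d$ in $\FQ[x,y]$. We identify it with the polynomials in $t$ of degree at most $d$ by putting $x=t$ and $y=1$. The places are then the irreducible forms up to scalars, the place at infinity being $y$. Every non-zero form of degree less than $r$ divides
\begin{equation}\label{Lambda}
\Lambda_r=\prod_{d=1}^{r-1}\bigl(x^{q^d}y-xy^{q^d}\bigr),
\qquad\text{and}\qquad \deg\Lambda_r\le 3q^{r-1}.
\end{equation}

\begin{lem}[The upper bound]\label{upper}
If $N\le q^r$ and $q\ge 2r-2$, then
\[
M_q(n)\le 2N-\omega_q(N)\le 2N-N/r+1.
\]
\end{lem}

\begin{proof}
List the places by non-decreasing degree, starting with $x$, and take the first $\omega_q(N)$ of them. The places of degree at most $r$ have total degree at least $q^r+1$. The chosen places therefore have degree at most $r$, and their total degree $D$ satisfies $N-r<D\le N$. This gives the second inequality.

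Replace $x$ by $x^{N-D+1}$. We now have $\omega_q(N)$ pairwise coprime moduli of degree at most $r$ and of total degree $N$, so the residues of $uv\in S_{2n}$ determine it linearly. The modulus $y$ costs one multiplication. For any other modulus, of degree $d$, we reduce $u$ and $v$ and multiply the remainders by evaluating at $2d-1\le q+1$ points of the projective line.
\end{proof}

For $h\in S_d^*$ and $Q\in S_l$, define $Qh\in S_{d-l}^*$ by $(Qh)(u)=h(Qu)$, with $Qh=0$ if $l>d$. For a non-zero form $Q$ of degree at most $d+1$, put
\[
H_Q^d=\{h\in S_d^*: Qh=0\}.
\]
This space has dimension $\deg Q$. By the Chinese remainder theorem, it is the direct sum of the spaces $H^d_{P^e}$ over the powers $P^e$ of places exactly dividing $Q$. The following is the classical structure theory of Hankel forms; see \cite[\S1.3]{IK99}.

\begin{lem}[Sylvester]\label{sylvester}
Let $0\ne h\in S_d^*$. The ideal of forms annihilating $h$ is generated by two forms, of degrees $\rho$ and $d+2-\rho$ with $\rho\le d+2-\rho$. Moreover,
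\[
\dim S_lh=\min\{l+1,\ \rho,\ d-l+1\}\qquad(0\le l\le d).
\]
\end{lem}

We call $\rho$ the \emph{order} of $h$. If $2\rho\le d+1$ then the generator of degree $\rho$ is unique up to scalars, and we call it the \emph{denominator} $\den h$. The zero functional has order $0$ and denominator $1$. When the denominator is defined, Lemma \ref{sylvester} gives
\begin{align}
Qh=0 &\iff \den h\mid Q, &&\text{if }\deg Q<d+2-\rho, \label{divides}\\
S_lh&=H^{d-l}_{\den h}, &&\text{if }\rho\le\min\{l+1,\ d-l+1\}. \label{generates}
\end{align}

Now fix an algorithm \eqref{algorithm}. We refer to the elements of $H=S_{2n}^*$ as \emph{words}, and abbreviate $H_Q^{2n}$ to $H_Q$. Each word satisfies
\begin{equation}\label{word}
h(uv)=\sum_{i=1}^R h(c_i)\,a_i(u)\,b_i(v)\qquad(u,v\in S_n).
\end{equation}
The $c_i$ span $S_{2n}$, so $h\mapsto(h(c_i))_i$ realises $H$ as a code of length $R$ and dimension $N$. The \emph{support} of $h$ is $\{i:h(c_i)\ne0\}$, and its \emph{weight} is the size of its support. By \eqref{word} and Lemma \ref{sylvester}, the order of a word is at most its weight. The support of a subspace $W\le H$ is the union of the supports of its elements.

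A \emph{shortening} is a subspace of $H$ defined by some of the equations $h(c_i)=0$. A \emph{basis set} is a set $J$ of indices such that $(c_j)_{j\in J}$ is a basis of $S_{2n}$. The shortenings are precisely the subspaces spanned by part of the dual basis $(h_j)_{j\in J}$, for some basis set $J$. In particular,
\begin{equation}\label{singleton}
|\supp W|\le R-N+\dim W\qquad\text{for every shortening }W.
\end{equation}

For $W\le H$ and $0\le m\le 2n$, let $S_mW\le S_{2n-m}^*$ be the span of the elements $ph$ with $p\in S_m$ and $h\in W$. Its orthogonal complement is
\[
I_m(W)=\{Q\in S_{2n-m}: Qh=0\text{ for all }h\in W\}.
\]
Much of our work concerns the quantity
\[
f_m(W)=\dim S_mW=N-m-\dim I_m(W).
\]
Suppose that $m\le n$, and that $W$ is spanned by words of order at most $m$ whose denominators have least common multiple $G$. Then \eqref{generates} gives
\begin{equation}\label{lcm}
f_m(W)=\min\{\deg G,\ N-m\}.
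\end{equation}

Spaces of small support obey an exact bound. The next lemma is a version of the arguments in \cite{KB89,Wi77}.

\begin{lem}[Small supports]\label{small}
Let $W\le H$ satisfy $|\supp W|\le n$, and let $G$ be the least common multiple of the denominators of its words. Then $\deg G\le|\supp W|$. Moreover, for some $s\ge0$ there are $s$ distinct places dividing $G$, of total degree at most $\dim W$, such that
\[
|\supp W|\ge 2\dim W-s.
\]
\end{lem}

\begin{proof}
Let $V\le W$. By \eqref{word}, the space $S_nV$ lies in the span of the $b_i$ with $i\in\supp V$. Hence, by \eqref{lcm}, the least common multiple of the denominators in $V$ has degree at most $|\supp V|$. Taking $V=W$ proves the first assertion.

Let $k=\dim W\ge1$ and $e=|\supp W|-k$. Choose a basis of $W$ in systematic form, so that any $l$ of its members have joint support of size at most $e+l$. By \eqref{divides}, the denominators of the basis words have least common multiple $G=P_1^{e_1}P_2^{e_2}\cdots$. Selecting one basis word for each of the first $l$ factors gives
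\[
D_l:=\sum_{j\le l}e_j\deg P_j\le e+l.
\]
Since $W\le H_G$ we have $\deg G\ge k$, so there is a least $l$ with $D_l\ge k$. If $D_l=k$, take $s=l$. If $D_l>k$, take $s=l-1$. In both cases $D_s\le k$ and $e\ge k-s$.
\end{proof}

\section{Spaces with large support}\label{large}

Here we prove Theorem \ref{approx}, in a stronger form that will be needed later. It rests on the following lemma.

\begin{lem}[Koszul bound]\label{koszul}
For every subspace $W\le H$ and every $0\le m\le 2n$, one has
\[
|\supp W|\ge N+1-\sqrt{(N+1)(N+1-f_m(W))}.
\]
\end{lem}

\begin{prop}[Greedy extension]\label{greedy}
Let $r\ge2$ and $3q^{r-1}\le m\le n$. Then every shortening $W$ satisfies
\[
R\ge 2N-\dim W-\frac{N-f_m(W)}{r}-\sqrt{(N+1)(2m+1)}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{approx}, assuming Proposition \ref{greedy}]
If $3q^{r-1}>n$ then the claim follows from $R\ge N$. Otherwise take $W=0$ and $m=3q^{r-1}$, and note that $(N+1)(2m+1)\le 14Nq^{r-1}$.
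\end{proof}

The finiteness of the field enters through the next observation.

\begin{lem}[One step]\label{step}
Let $r\ge 2$ and $3q^{r-1}\le m\le n$, and let $W\le H$ satisfy $f_{2m}(W)<N-2m$. Then every basis of $H$ contains a word $h$ such that
\[
f_m(W+\FQ h)\ge f_m(W)+r.
\]
\end{lem}

\begin{proof}
Choose $0\ne Q\in I_{2m}(W)$. As $h$ runs through the basis, the functionals $Qh$ span $S_{2m}^*$. They are therefore not all annihilated by the form $\Lambda_r$ in \eqref{Lambda}, and so some $Qh$ has order at least $r$. By Lemma \ref{sylvester}, the restriction of $S_mh$ to $QS_m$ has dimension at least $r$. The restriction of $S_mW$ to $QS_m$ is zero, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{greedy}, assuming Lemma \ref{koszul}]
Write $W$ as the span of part of the dual basis of a basis set. Adjoin further members of this dual basis, using Lemma \ref{step}. After at most $(N-f_m(W))/r$ steps we reach a shortening $W'$ with $f_{2m}(W')=N-2m$. Now apply Lemma \ref{koszul} to $W'$, with $2m$ in place of $m$, and compare with \eqref{singleton}.
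\end{proof}

It remains to establish the Koszul bound. We use Serre duality on the projective line, and the fact that every vector bundle on it is a direct sum of line bundles, over any field \cite{HM82}.

\begin{proof}[Proof of Lemma \ref{koszul}]
We may assume that $k=\dim W\ge1$. Let $\cL=\cO(-2n-2)$, so that $H=H^1(\mathbb P^1,\cL)$. The inclusion $W\le H^1(\mathbb P^1,\cL)$ is the connecting map of an extension
\[
0\to\cL\to\cE\to W\otimes\cO\to0.
\]
Write $\cE\cong\bigoplus_{j=0}^k\cO(-e_j)$, where $\sum_je_j=N+1$. The connecting map is injective, so $H^0(\cE)=0$ and each $e_j$ is positive. Twisting by $\cO(m)$ identifies $H^1(\cE(m))$ with $S_{2n-m}^*/S_mW$. Hence $e_j-m-1\le N-m-f_m(W)$ for each $j$, and so
\begin{equation}\label{squares}
\sum_je_j^2\le (N+1)(N+1-f_m(W)).
\end{equation}

Passing to exterior algebras gives an exact sequence
\[
0\to \textstyle\bigwedge W\otimes\cL\to\bigwedge\cE\to\bigwedge W\otimes\cO\to0.
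\]
After twisting by $\cO(n)$, its connecting map $\partial:\bigwedge W\otimes S_n\to\bigwedge W\otimes S_n^*$ is
\[
\partial(h_1\wedge\cdots\wedge h_p\otimes u)=\sum_{l=1}^p(-1)^{l-1}\,h_1\wedge\cdots\wedge\widehat{h_l}\wedge\cdots\wedge h_p\otimes uh_l.
\]
Indeed, split the original extension over each of the two standard affine charts. The two lifts of $h\in W$ differ by a cocycle representing $h$, and the formula follows on expanding the difference of the two lifted wedge products, since $\bigwedge^2\cL=0$.

By \eqref{word}, we have $\partial=\sum_i\iota_i\otimes T_i$, where $T_i(u)=a_i(u)b_i$ and $\iota_i$ is contraction by the functional $h\mapsto h(c_i)$. This contraction has rank $2^{k-1}$ if $i\in\supp W$, and is zero otherwise. Thus $\partial$ has rank at most $2^{k-1}|\supp W|$.

On the other hand, the kernel of $\partial$ is $H^0(\bigwedge\cE\otimes\cO(n))$, whose dimension is
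\[
\sum_{I\subseteq\{0,\ldots,k\}}\max\{0,\ n+1-e_I\},\qquad e_I=\sum_{j\in I}e_j.
\]
For a uniformly random set $I$, the variable $e_I$ is symmetric about $n+1$ and has variance $\frac14\sum_je_j^2$. By Cauchy's inequality, the kernel has dimension at most $2^{k-1}(\sum_je_j^2)^{1/2}$. The domain has dimension $2^{k-1}(N+1)$, so
\[
|\supp W|\ge N+1-\Bigl(\sum_je_j^2\Bigr)^{1/2},
\]
and \eqref{squares} finishes the proof.
\end{proof}

\section{Words of low weight}\label{light}

The following conventions remain in force until the end of the paper. Fix $r\ge2$, and let $(q,n)$ run through a sequence along which
\begin{equation}\label{regime}
q^{r-1}=o(N),\qquad N\le q^r.
\end{equation}
In particular $q\to\infty$. For each term of the sequence we fix an algorithm of length $R=M_q(n)$. Asymptotic notation refers to this sequence, and we freely discard finitely many terms. If Theorem \ref{main} or Theorem \ref{structure} failed for every choice of constant, then it would fail at every term of such a sequence. It therefore suffices to prove both theorems in this setting.

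By Lemma \ref{upper},
\begin{equation}\label{short}
R\le 2N-N/r+1\le 2N.
\end{equation}
Substituting this into Proposition \ref{greedy}, we find that if $3q^{r-1}\le m=o(N)$ then
\begin{equation}\label{slow}
f_m(W)\le r\dim W+o(N),
\end{equation}
uniformly over all shortenings $W$. The aim of this section is to draw the following consequence.

\begin{prop}[Light words are everywhere]\label{everywhere}
There is an integer $w=o(N)$ such that every shortening of dimension at least $w$ contains a non-zero word of weight at most $w$.
\end{prop}

We prove this by repeatedly shrinking the support.

\begin{lem}[Shrinking the support]\label{shrink}
There exists $c=c(r)>0$ with the following property, for each fixed $\eps>0$ and all large $N$. Every shortening $W$ with $\dim W\ge\eps N$ contains a shortening $W'$ such that
\[
\dim W'\ge c\dim W,\qquad |\supp W'|\le(1-c)|\supp W|.
\]
\end{lem}

\begin{proof}[Proof of Proposition \ref{everywhere}, assuming Lemma \ref{shrink}]
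Fix $\eps>0$, and choose $l$ with $2(1-c)^l\le\eps$. Applying the lemma $l$ times shows that, for large $N$, every shortening of dimension at least $\eps N$ contains a non-zero subspace with support of size at most $\eps N$. Now let $\eps$ tend to zero sufficiently slowly.
\end{proof}

We shall need a linear form of Pl\"unnecke's inequality. The proof is that of Petridis \cite{Pe12}, which Lecouvey \cite{Le14} adapted to dimensions. For a subset $B$ and a subspace $V$ of an algebra, we write $BV$ for the span of the products.

\begin{lem}[Linear Pl\"unnecke inequality]\label{plunnecke}
Let $B$ be a finite subset, and $V$ a non-zero finite-dimensional subspace, of a commutative algebra. If $\dim BV\le\kappa\dim V$, then $\dim BBU\le\kappa^2\dim U$ for some non-zero subspace $U\le V$.
\end{lem}

\begin{proof}
Choose $0\ne U\le V$ minimising $\kappa_0=\dim BU/\dim U$. We show by induction that $\dim BDU\le\kappa_0\dim DU$ for every finite set $D$; the lemma is then the case $D=B$. The empty set is trivial. Let $D'=D\cup\{z\}$ and $U_0=\{u\in U:zu\in DU\}$. Then
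\[
\dim D'U=\dim DU+\dim U-\dim U_0.
\]
As $zBU_0\le BDU$, we also have
\[
\dim BD'U\le\dim BDU+\dim BU-\dim BU_0.
\]
Minimality gives $\dim BU_0\ge\kappa_0\dim U_0$, which completes the induction.
\end{proof}

For a subspace $W\le H$ and $i\in\supp W$, write
\[
W(i)=\{h\in W:h(c_i)=0\},\qquad \Delta_m(W,i)=f_m(W)-f_m(W(i)).
\]
If $V\le W$ and $i\in\supp V$, then $W=V+W(i)$. Thus $S_mV/S_mV(i)$ maps onto $S_mW/S_mW(i)$, and
\begin{equation}\label{monotone}
\Delta_m(V,i)\ge\Delta_m(W,i).
\end{equation}

\begin{proof}[Proof of Lemma \ref{shrink}]
Let $k=\dim W\ge\eps N$. By \eqref{regime}, we may choose $m=o(N)$ such that $m\ge3q^{r-1}$ and $qm/N\to\infty$. Then \eqref{slow} gives $f_m(W)\le2rk$. Put $K=12r^2$ and $\kappa=24r^2$.

\medskip\noindent\emph{Step 1: a well-behaved shortening.}
Starting from $V=W$, replace $V$ by $V(i)$ for as long as some $i\in\supp V$ has $\Delta_{2m}(V,i)=0$. The resulting shortening $W_1$ satisfies
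\[
f_{2m}(W_1)=f_{2m}(W)\ge\dim x^{2m}W\ge k-2m.
\]
Hence $\dim W_1\ge 2k/(3r)$, by \eqref{slow}. Next, replace $V$ by $V(i)$ for as long as some $i\in\supp V$ has $\Delta_m(V,i)>K$. This happens at most $2rk/K=k/(6r)$ times. In view of \eqref{monotone}, we arrive at a shortening $W_2$ with $\dim W_2\ge k/(2r)$ and
\[
\Delta_{2m}(W_2,i)\ge1,\qquad\Delta_m(W_2,i)\le K\qquad(i\in\supp W_2).
\]

\medskip\noindent\emph{Step 2: a place for each index.}
Let $i\in\supp W_2$, and choose $Q\in I_{2m}(W_2(i))\setminus I_{2m}(W_2)$. Then there is a non-zero $\mu\in S_{2m}^*$ such that
\[
Qh=h(c_i)\mu\qquad(h\in W_2).
\]
For $p\in S_m$, the form $pQ$ lies in $I_m(W_2(i))$, and it lies in $I_m(W_2)$ if and only if $p\mu=0$. Therefore $\dim S_m\mu\le K$, so $\mu$ has order at most $K$. Let $P_i$ be a place dividing $\den\mu$, and note that $\deg P_i\le K$.

We claim that for $l\le m$, $p_j\in S_l$ and $h_j\in W_2$,
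\begin{equation}\label{relation}
\sum_jp_jh_j=0\quad\Longrightarrow\quad P_i\ \Big|\ \sum_jh_j(c_i)p_j.
\end{equation}
After multiplying by a power of a linear form coprime to $P_i$, we may assume that $l=m$. Multiplying the relation by $Q$ then shows that $\sum_jh_j(c_i)p_j$ annihilates $\mu$, and \eqref{divides} proves the claim.

For a place $P$, let $\Gamma_P=\{i\in\supp W_2:P_i=P\}$. We next show that the projection of $W_2$ to the coordinates in $\Gamma_P$ has dimension $o(N)$. Call this dimension $s$, suppose that $s\ge1$, and put $d=\deg P\le K$. For $d\le l\le m$, the implication \eqref{relation} provides a surjection
\[
S_lW_2\longrightarrow(S_l/PS_{l-d})^s.
\]
Its kernel contains $PS_{l-d}W_2$. Multiplication by $P$ has a kernel of dimension $d$, so $f_l(W_2)\ge f_{l-d}(W_2)-d+sd$. Iterating this gives $N\ge(s-1)d\lfloor m/d\rfloor$, whence
\begin{equation}\label{oneplace}
s\le1+2N/m=o(N).
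\end{equation}
In particular, the subspace $W_3$ of words in $W_2$ that vanish on $\Gamma_y$ has dimension at least $k/(3r)$.

\medskip\noindent\emph{Step 3: the Frobenius map.}
None of the places $P_i$ with $i\in\supp W_3$ is at infinity. We may therefore regard $W_3$, via $h\mapsto(h(c_i))_i$, as a subspace of the algebra
\[
\cA=\prod_{i\in\supp W_3}\FQ[t]/(P_i).
\]
For the rest of this step, products are taken in $\cA$. Let
\[
B_1=\{1,t,\ldots,t^m\},\qquad B_2=\{1,t^q,\ldots,t^{qm}\},\qquad B=B_1\cup B_2.
\]
By \eqref{relation}, we have $\dim B_1W_3\le f_m(W_3)\le2rk$. The map $z\mapsto z^q$ is an $\FQ$-algebra automorphism of $\cA$. It fixes $W_3$ pointwise and carries $B_1$ to $B_2$. Consequently $\dim BW_3\le4rk$.

Every $V\le W_3$ with $\dim V\ge\frac12\dim W_3$ thus satisfies $\dim BV\le\kappa\dim V$. Apply Lemma \ref{plunnecke} repeatedly, each time to a complement in $W_3$ of the sum of the subspaces found so far. This yields $W_4\le W_3$ with
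\[
\dim W_4\ge\tfrac12\dim W_3\ge k/(6r),\qquad \dim BBW_4\le\kappa^2\dim W_4.
\]
Since $m\ge q$, the set $BB$ contains $1,t,\ldots,t^{qm}$. The product of the distinct places $P_i$ has degree at most $KR\le qm$. By the Chinese remainder theorem, the space $BBW_4$ contains the projection of $W_4$ to each $\Gamma_P$. Writing $s_P$ for the dimension of this projection, we obtain
\[
\dim W_4\le\sum_Ps_P\le\kappa^2\dim W_4.
\]

\medskip\noindent\emph{Step 4: removing the heaviest places.}
Order the places with $s_P>0$ by decreasing value of $|\Gamma_P\cap\supp W_4|/s_P$. Take the shortest initial segment over which $\sum s_P\ge\frac13\dim W_4$. By \eqref{oneplace}, this sum is at most $\frac12\dim W_4$. The corresponding sets $\Gamma_P$ cover a proportion at least $c=1/(3\kappa^2)$ of $\supp W_4$. The words of $W_4$ that vanish on these sets therefore form a subspace $W_5$ with
\[
\dim W_5\ge k/(12r)\ge ck,\qquad|\supp W_5|\le(1-c)|\supp W|.
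\]
Take $W'$ to be the shortening consisting of all words of $W$ supported in $\supp W_5$.
\end{proof}

\section{The structure of an optimal algorithm}\label{local}

We say that an index $i$ is \emph{local} if $a_i,b_i\in H_P^n$ for some place $P$ of degree $r$. Theorem \ref{structure} asserts that all but $o(N)$ indices are local. We deduce it from the corresponding statement for the indices outside a basis set.

\begin{prop}[Outside a basis set]\label{outside}
For every basis set $J$, all but $o(N)$ of the indices outside $J$ are local.
\end{prop}

\begin{proof}[Proof of Theorem \ref{structure}, assuming Proposition \ref{outside}]
Suppose that, along a subsequence, there is a set $E$ of $\lfloor\eps N\rfloor$ non-local indices, where $0<\eps<1/4$ is fixed. Let $W$ be the space of words supported in $E$. Extend a maximal independent subfamily of $(c_i)_{i\notin E}$ to obtain a basis set $J$. Then $|J\cap E|=\dim W$, so Proposition \ref{outside} gives $\dim W\ge|E|-o(N)$. There are only $q+1$ places of degree $1$, so Lemma \ref{small} gives
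\[
|E|\ge|\supp W|\ge\tfrac32\dim W-(q+1)\ge\tfrac32|E|-o(N),
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{outside}]
Let $w$ be as in Proposition \ref{everywhere}. We may enlarge it so that $w\ge3q^{r-1}$. Call a word \emph{light} if its weight is at most $w$, and put $m=2w$. Choose $\delta=o(N)$, with $\delta\ge m$, which bounds the error term in \eqref{slow} for both $m$ and $2m$.

\medskip\noindent\emph{Step 1: a space spanned by light words.}
Let $k=\lfloor(N-3\delta)/r\rfloor$. Every shortening of dimension at most $k$ has $f_{2m}\le rk+\delta\le N-2\delta$, with strict inequality in the first step if its dimension is less than $k$. We may therefore apply Lemma \ref{step} $k$ times to the dual basis of $J$, starting from the zero space. This gives a set $T\subseteq J$ of size $k$ such that the words $h_j$ $(j\in T)$ span a shortening with $f_m\ge rk$.

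Shorten this space further at indices with $\Delta_m=0$, for as long as possible. We obtain a shortening $W$ such that
\[
rk\le f_m(W)\le N-2\delta,\qquad \Delta_m(W,i)\ge1\quad(i\in\supp W).
\]
By \eqref{slow}, we have $\dim W=N/r-o(N)$. Moreover, by \eqref{short},
\begin{equation}\label{room}
\supp W\subseteq J^c\cup T,\qquad|J^c\cup T|=R-N+k\le N+1.
\end{equation}

Let $V$ be the span of the light words in $W$. Choose $\dim V$ coordinates on which $V$ projects isomorphically. The words of $W$ vanishing at these coordinates form a shortening complementary to $V$. This shortening has no non-zero light word, so its dimension is less than $w$. Hence
\[
\dim V=N/r-o(N).
\]
Let $G$ be the least common multiple of the denominators of the light words in $W$. Since $f_m(V)<N-m$, equation \eqref{lcm} shows that $\deg G<N$. Each $h\in V\le H_G$ thus has a unique decomposition $h=\sum_{P\mid G}h^P$, with $h^P\in H_{P^e}$ and $P^e\,\|\,G$. Note that $\deg P^e\le w$.

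\medskip\noindent\emph{Step 2: attaching indices to places.}
Let $i\in\supp V$, and choose $Q\in I_m(W(i))\setminus I_m(W)$. Take a light word $g\in V$ with $g(c_i)=1$. Then $Qg\ne0$, so $Qg^P\ne0$ for some place $P$. We fix one such place, and say that $i$ is \emph{attached} to $P$.

If $h\in V$ is light, then $h-h(c_i)g$ is annihilated by $Q$. It also lies in $H_D$, for some $D\mid G$ with $\deg D\le m$. Multiplication by $Q$ respects the decompositions of $H_D$ and $H_D^m$ according to places, so
\[
Qh^P=h(c_i)\,Qg^P.
\]
By linearity, this holds for every $h\in V$. As $\deg Q=2n-m$ and $h^P$ has order at most $w$, we conclude from \eqref{divides} that
\begin{equation}\label{kernel}
V(i)=\{h\in V:\den h^P\text{ divides }Q\}.
\end{equation}
For a given $P$, the subspaces on the right-hand side are nested as $Q$ varies. Therefore all indices attached to $P$ determine the same hyperplane $V(i)$. If $P\,\|\,G$, then this hyperplane is $\{h\in V:h^P=0\}$.

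Choose $\dim V$ indices on which $V$ projects isomorphically. They are attached to distinct places, at most $3q^{r-1}$ of which have degree less than $r$. Let $\cG$ be the set of those that have degree $r$ and divide $G$ exactly once. Each of the remaining places of degree at least $r$ contributes at least $r+1$ to $\deg G$. Since $\deg G<N$, it follows that
\[
|\cG|=N/r-o(N),\qquad G=G_0\prod_{P\in\cG}P,\qquad\deg G_0=o(N).
\]
For $P\in\cG$, the components $h^P$ with $h\in V$ form a line $\FQ\eta_P\le H_P$. By our choice of indices, there are words
\[
g_P\in V\cap(\eta_P+H_{G_0})\qquad(P\in\cG).
\]
Let $A_P$ be the set of indices attached to $P\in\cG$, and let $A_0$ be the set of indices attached to divisors of $G_0$. By \eqref{kernel}, the word $g_P$ is supported in $A_P\cup A_0$.

\medskip\noindent\emph{Step 3: the set $A_0$ is small.}
Let $V'=V\cap\bigoplus_{P\in\cG}\FQ\eta_P$. Then $\dim V'\ge\dim V-\deg G_0$, so $V'$ has codimension $z=o(N)$ in $\bigoplus_{P\in\cG}\FQ\eta_P$. Take a basis of $V'$ in systematic form with respect to the $\eta_P$. Its members have order at most $m'=r(z+1)=o(N)$, and their denominators involve at least $\dim V'$ places of degree $r$. By \eqref{lcm}, we have $f_{m'}(V')\ge N-o(N)$. Lemma \ref{koszul} and \eqref{kernel} now give
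\[
\sum_{P\in\cG}|A_P|\ge|\supp V'|\ge N-o(N).
\]
Comparing with \eqref{room}, we see that $|A_0|=o(N)$.

\medskip\noindent\emph{Step 4: most of the sets $A_P$ consist of local indices.}
The space
\[
U=\{u\in S_n:\ G_0\mid u,\ \ a_i(u)=0\text{ for all }i\in A_0\}
\]
has codimension $o(N)$. Applying \eqref{word} to $g_P$ gives
\begin{equation}\label{block}
\eta_P(uv)=\sum_{i\in A_P}g_P(c_i)\,a_i(u)\,b_i(v)\qquad(u\in U,\ v\in S_n).
\end{equation}
The space $U$ maps onto $S_n/PS_{n-r}$ unless $U^\perp\cap H_P^n\ne0$. Any $\lfloor(n+1)/r\rfloor$ of the spaces $H_P^n$ are independent, so there are at most $\dim U^\perp=o(N)$ exceptional places $P\in\cG$. For every other $P\in\cG$, the functionals $u\eta_P$ with $u\in U$ fill the $r$-dimensional space $H_P^n$. Then \eqref{block} shows that $H_P^n$ lies in the span of $\{b_i:i\in A_P\}$. By symmetry, after discarding a further $o(N)$ places, it also lies in the span of $\{a_i:i\in A_P\}$.

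We are left with $N/r-o(N)$ places, each satisfying $|A_P|\ge r$. By \eqref{room}, equality holds for all but $o(N)$ of them, and in that case $a_i,b_i\in H_P^n$ for every $i\in A_P$. We have thus found $N-o(N)$ local indices in $J^c\cup T$, a set of size at most $N+1$.
\end{proof}

\section{The exact count}\label{exact}

In this final section we prove Theorem \ref{main}. For a place $P$ of degree $r$, we regard $H_P^n\otimes H_P^n$ as the space of bilinear forms on $S_n$ that depend only on residues modulo $P$. Such a form is \emph{Hankel} if it equals $\eta(uv)$ for some $\eta\in H_P$. The next lemma says that these local forms can contribute to a word only in the obvious way.

\begin{lem}[No accidental relations]\label{rigid}
Let $\cG$ be a set of at most $2N$ places of degree $r$, let $\Phi_P\in H_P^n\otimes H_P^n$ for $P\in\cG$, and let $h\in H$. Suppose that the bilinear form
\[
\Phi(u,v)=h(uv)-\sum_{P\in\cG}\Phi_P(u,v)
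\]
has rank at most $\rho$, where $\rho=o(N)$. Then all but $O_r(\rho)$ of the $\Phi_P$ are Hankel.
\end{lem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Lemma \ref{rigid}]
By Lemma \ref{upper}, it suffices to show that $R\ge2N-\omega_q(N)$. Since $R$ is minimal, the forms $a_i\otimes b_i$ are linearly independent. For a place $P$ of degree $r$, put
\[
Z_P=\{i:a_i,b_i\in H_P^n\},\qquad \Phi_P(h)=\sum_{i\in Z_P}h(c_i)\,a_i\otimes b_i\quad(h\in H).
\]
The sets $Z_P$ are disjoint, each has size at most $r^2$, and at most $2N$ of them are non-empty. By Theorem \ref{structure}, they cover all but $o(N)$ indices.

By \eqref{word} and Lemma \ref{rigid}, for each word $h$ there are only $o(N)$ places at which $\Phi_P(h)$ fails to be Hankel, uniformly in $h$. For each $P$, the words for which $\Phi_P(h)$ is Hankel form a subspace of $H$, and a proper subspace misses at least half of $H$. Double counting shows that this subspace is proper for only $o(N)$ places.

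Let $\cG$ be the set of places $P$ of degree $r$ such that $Z_P\ne\emptyset$ and $\Phi_P(h)$ is Hankel for every $h$. The set $Z_0$ of indices outside $\bigcup_{P\in\cG}Z_P$ then has size $o(N)$. Write $V_P$ and $V_0$ for the spaces of words supported in $Z_P$ and $Z_0$, respectively. If $P\in\cG$ and $h\in H$, then $\Phi_P(h)$ equals $\eta(uv)$ for some $\eta\in H_P$. By the independence of the $a_i\otimes b_i$, the word $\eta$ agrees with $h$ on $Z_P$ and vanishes elsewhere. Therefore
\begin{equation}\label{direct}
H=V_0\oplus\bigoplus_{P\in\cG}V_P,\qquad V_P\le H_P.
\end{equation}
Every non-zero word in $V_P$ has order $r$, and hence weight at least $r$. The Singleton bound gives $|Z_P|\ge\dim V_P+r-1$ whenever $V_P\ne0$. Thus
\begin{equation}\label{pieces}
|Z_P|\ge
\begin{cases}
2\dim V_P-1,&\text{if }\dim V_P=r,\\
2\dim V_P,&\text{otherwise.}
\end{cases}
\end{equation}

Let $G$ be the least common multiple of the denominators in $V_0$, so that $\deg G\le|Z_0|$ by Lemma \ref{small}. Let $\cG'$ be the set of places in $\cG$ that do not divide $G$, and put
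\[
W=V_0\oplus\bigoplus_{P\in\cG\setminus\cG'}V_P.
\]
Then $|\supp W|\le|Z_0|+r^2\deg G=o(N)$. Every word of $W$ is annihilated by $G$, so its denominator divides $G$. Lemma \ref{small} provides $s$ distinct places dividing $G$, of total degree at most $\dim W$, such that $|\supp W|\ge2\dim W-s$.

Let $s'$ be the number of $P\in\cG'$ with $\dim V_P=r$. By \eqref{direct} and \eqref{pieces},
\[
R\ge|\supp W|+\sum_{P\in\cG'}|Z_P|\ge2N-s-s'.
\]
The $s+s'$ places in question are distinct, and their total degree is at most $\dim W+\sum_{P\in\cG'}\dim V_P=N$. Hence $s+s'\le\omega_q(N)$, as required.
\end{proof}

We finish by supplying the proof of the lemma.

\begin{proof}[Proof of Lemma \ref{rigid}]
As $r\ge2$, each $P\in\cG$ is a finite place. Let $\theta_P\in\mathbb F_{q^r}$ be a root of it, and let $\Tr$ denote the trace from $\mathbb F_{q^r}$ to $\FQ$. Every $\FQ$-linear endomorphism of $\mathbb F_{q^r}$ is a linearised polynomial, so
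\[
\Phi_P(u,v)=\sum_{j=0}^{r-1}\Tr\bigl(\lambda_{P,j}\,u(\theta_P^{q^j})\,v(\theta_P)\bigr)
\]
for some $\lambda_{P,j}\in\mathbb F_{q^r}$. This form is Hankel if $\lambda_{P,j}=0$ for all $j\ge1$. It therefore suffices to fix $j\ge1$ and bound the number of $P$ with $\lambda_{P,j}\ne0$. Put $e=q^j$.

We first isolate the terms with this value of $j$. Regard $\Phi$ as a linear functional on polynomials in two variables $\xi,\tau$, of degree at most $n$ in each, taking $u(\xi)v(\tau)$ to $\Phi(u,v)$. Let
\[
\Pi(\xi,\tau)=\prod_{\substack{0\le l<r\\ l\ne j}}(\xi-\tau^{q^l}).
\]
This polynomial has at most $2^{r-1}$ terms, and degree $o(N)$. It vanishes on the diagonal, and at $(\theta_P^{q^l},\theta_P)$ for $l\ne j$, but not at $(\theta_P^e,\theta_P)$. Consequently, for $u$ and $v$ of degree at most $n'=\lfloor n/2\rfloor$, we have
\[
\Psi(u,v):=\Phi\bigl(\Pi(\xi,\tau)u(\xi)v(\tau)\bigr)=\sum_{P\in\cG}\Tr\bigl(\lambda'_P\,u(\theta_P^e)\,v(\theta_P)\bigr),
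\]
where $\lambda_P'\ne0$ if and only if $\lambda_{P,j}\ne0$. The form $\Psi$ has rank at most $2^{r-1}\rho$.

Let $s=\lfloor n'/e\rfloor$ and $L=10r$. Since $q\le e=o(N)$, we have $Ls=o(N)$ and $N/5\le es\le n'$. By counting dimensions, there is a non-zero $F\in\FQ[t]$ with $\deg F\le(L+1)2^{r-1}\rho$ such that the polynomials
\[
F,\ t^sF,\ \ldots,\ t^{Ls}F
\]
all lie in the left kernel of $\Psi$; note that their degrees are $o(N)$. Pairing $t^{ls}F$ with $1,t,\ldots,t^{n'}$, for $0\le l\le L$, we obtain
\[
\sum_{P\in\cG}\Tr\bigl(\lambda_P'\,F(\theta_P)^e\,\theta_P^z\bigr)=0\qquad(0\le z\le Les).
\]
As $Les\ge2rN\ge r|\cG|$, the Chinese remainder theorem forces $\lambda'_PF(\theta_P)^e=0$ for every $P\in\cG$. Thus each place with $\lambda_{P,j}\ne0$ divides $F$, and there are at most $\deg F=O_r(\rho)$ such places.
\end{proof}

\end{document}
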